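\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conclusion}[theorem]{Conclusion}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{discussion}[theorem]{Discussion}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\newtheorem{notation}[theorem]{Notation}

\newcommand{\otp}{{\rm otp}}
\newcommand{\cf}{{\rm cf}}
\newcommand{\rest}{{\restriction}}
\newcommand{\lex}{<_{\rm lex}}
\newcommand{\cH}{{\mathscr H}}
\newcommand{\bc}{{\mathbf c}}
\newcommand{\opow}[2]{#1^{\langle #2\rangle}}

\begin{document}

\title{Failure of $\kappa^+\to(\kappa^+,\alpha)^2$ for uncountable $\kappa$}
\author{Claude}
\date{Autonomous unpublished manuscript}

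\begin{abstract}
We prove in ZFC that for every uncountable cardinal $\kappa$ there is an
ordinal $\alpha<\kappa^+$ such that $\kappa^+\nrightarrow(\kappa^+,\alpha)^2$.
So Todor\v{c}evi\'c's theorem, that consistently
$\omega_1\to(\omega_1,\alpha)^2$ for all countable $\alpha$, has no analogue
at $\aleph_2$ or at any larger successor cardinal.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

\subsection{Can Todor\v{c}evi\'c's Relation Hold Above $\aleph_1$?}\

The relation $\lambda\to(\lambda,\alpha)^2$ says that every graph on $\lambda$
has an independent set of cardinality $\lambda$ or a clique of order type
$\alpha$. For $\lambda=\kappa^+$ the main case is $\kappa=\kappa^{<\kappa}$;
see \ref{z4} for the other case. Then the relation holds for $\alpha=\kappa+1$,
by Erd\H{o}s--Rado \cite{ER}, and fails for $\alpha=\kappa^+$, by
Sierpi\'nski's colouring. Hajnal \cite{Ha} proved that it fails already for
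$\alpha=\kappa+2$ if $2^\kappa=\kappa^+$.

For $\kappa=\aleph_0$, Hajnal's theorem needs some hypothesis beyond ZFC.
Todor\v{c}evi\'c \cite{To83} proved it consistent that
\begin{enumerate}
\item[$\boxplus_\lambda$] $\lambda\to(\lambda,\alpha)^2$ for every
$\alpha<\lambda$
\end{enumerate}
holds for $\lambda=\aleph_1$. This left the following problem; for background
see \cite{HL} and \cite{RT}.

\begin{question}\label{x1}
Is $\boxplus_{\aleph_2}$ consistent? Is $\boxplus_{\kappa^+}$ consistent for
any uncountable $\kappa$, for instance a large cardinal?
\end{question}

The negative results known to us for $\kappa=\kappa^{<\kappa}$ all use an extra
hypothesis. Raghavan and Todor\v{c}evi\'c \cite{RT} obtain
$\kappa^+\nrightarrow(\kappa^+,\kappa+2)^2$ from a $\kappa^+$-Souslin tree.
Chen, Garti and Weinert \cite{CGW} obtain negative relations from versions of
the stick principle. Shelah \cite{Sh1036} and Todor\v{c}evi\'c--Xiong \cite{TX}
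show that certain strong forcing axioms at $\aleph_2$ are inconsistent. That
closes some routes to $\boxplus_{\aleph_2}$ but does not refute it.

We answer Question \ref{x1} negatively for all $\kappa$. To avoid confusion
with cardinal exponentiation, we write $\opow{\kappa}{\gamma}$ for the ordinal
power.

\begin{theorem}\label{x2}
For every uncountable cardinal $\kappa$,
\[
\kappa^+\nrightarrow\bigl(\kappa^+,\ \opow{\kappa}{\omega}\cdot\kappa+2\bigr)^2 .
\]
\end{theorem}

It follows that a cardinal $\lambda>\aleph_1$ satisfies $\boxplus_\lambda$ if
and only if it is strongly inaccessible, see \ref{b7}. In \S3 we lower the
ordinal to $\kappa+\omega$ when $\kappa$ is a successor cardinal and a standard
consequence of the generalized Martin's axiom holds. We do not determine the
least ordinal which works in ZFC. In particular, we do not decide whether
$\omega_2\to(\omega_2,\omega_1+2)^2$ is consistent.

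\subsection{Where Does the Graph Come From?}\

The key idea is taken from Shelah's proof that, for $\mu=\mu^{<\mu}>\aleph_0$,
colourings of clubs on $S^{\mu^+}_\mu$ cannot always be uniformized
\cite[Theorem 1.7]{Sh1036}. That proof develops \cite[Appendix, \S3]{Shf}, and
an earlier relative is \cite{DS}. It supposes that every instance of a problem
has a solution, and builds infinitely many instances, each recording the
solutions of the earlier ones. The cardinal arithmetic forces two ordinals to
look alike in all the instances. A least such pair gives a contradiction.

In \S1 we run this scheme twice, on sequences of $\kappa^+$ branches through
${}^{<\kappa}\kappa$. Recording more information can only lower the level at
which two branches split. So for each pair this level stabilizes, and at that
stage the last solution carries no new information. The outcome is a colouring
$\bc$ of pairs by natural numbers. It depends only on how the two branches
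split, and it is unbounded on every set of cardinality $\kappa^+$. This is the
step which has no counterpart for $\kappa=\aleph_0$.

In \S2 we use $\bc(\alpha,\beta)$ as a bound on the length
$\rho_2(\alpha,\beta)$ of Todor\v{c}evi\'c's walk from $\beta$ to $\alpha$
\cite{To87}. The ordinals within $n$ steps of $\beta$ form a set of small order
type, as in the Milner--Rado paradox \cite{MR}. This keeps the cliques short.
On the other hand, every $\alpha<\beta$ is within finitely many steps of
$\beta$. So countably many suitable neighbourhoods cover a large part of any
given large set, and this rules out large independent sets. The idea of bounding
a distance between ordinals by a quantity read off at a splitting point comes
from Todor\v{c}evi\'c's constructions from $\mathfrak b=\aleph_1$ in
\cite{To89}.

\subsection{Preliminaries}\

Everything in this subsection is known; see \cite{EHMR} and \cite{To07}. We
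include the short proofs.

\begin{notation}\label{z1}
1) For distinct functions $x,x'$ with the same ordinal as domain,
$\Delta(x,x')$ is the least $\xi$ with $x(\xi)\ne x'(\xi)$. If their values are
ordinals, $x\lex x'$ means $x(\xi)<x'(\xi)$ for this $\xi$. Note that
\[
x\lex x'\lex x''\quad\Rightarrow\quad
\Delta(x,x'')=\min\{\Delta(x,x'),\Delta(x',x'')\}.
\]

\noindent
2) $\cH(\kappa)$ is the family of sets hereditarily of cardinality $<\kappa$.
If $\kappa=\kappa^{<\kappa}$, then $\kappa$ is regular, and $\cH(\kappa)$ has
cardinality $\kappa$ and is closed under sequences of length $<\kappa$.

\noindent
3) A sequence indexed by a set of ordinals is identified with the sequence
obtained by listing that set in increasing order.
\end{notation}

Let $\kappa$ be regular and uncountable. Put $C_{\beta+1}=\{\beta\}$. For limit
$\beta<\kappa^+$ fix a club $C_\beta$ of $\beta$ of order type $\cf(\beta)$
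with $0\in C_\beta$. For $\alpha\le\beta<\kappa^+$ define
$\rho_2(\alpha,\beta)<\omega$ by
\[
\rho_2(\alpha,\alpha)=0,\qquad
\rho_2(\alpha,\beta)=1+\rho_2(\alpha,\min(C_\beta\setminus\alpha))
\ \text{ for }\alpha<\beta .
\]

\begin{claim}\label{z2}
1) The set $A_n(\beta)=\{\alpha\le\beta:\rho_2(\alpha,\beta)\le n\}$ has order
type $\le\opow{\kappa}{n}+1$.

\noindent
2) If $\delta\le\beta<\kappa^+$ and $\cf(\delta)=\kappa$, then for every large
enough $\alpha<\delta$,
\[
\rho_2(\alpha,\beta)=\rho_2(\delta,\beta)+\rho_2(\alpha,\delta).
\]
\end{claim}

\begin{proof}
1) We use induction on $n$, starting from $A_0(\beta)=\{\beta\}$. Divide
$A_{n+1}(\beta)\cap\beta$ into convex pieces according to the value
$\gamma=\min(C_\beta\setminus\alpha)$. The pieces are arranged in order type
$\le\kappa$, and the piece of $\gamma$ is included in $A_n(\gamma)$. So their
union has order type at most
$(\opow{\kappa}{n}+1)\cdot\kappa=\opow{\kappa}{n+1}$.

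\noindent
2) We use induction on $\beta$; the case $\beta=\delta$ is trivial. If
$\beta>\delta$, then $C_\beta\cap\delta$ is a proper initial segment of
$C_\beta$. So it has cardinality $<\kappa$ and is bounded in $\delta$. Hence
$\min(C_\beta\setminus\alpha)=\min(C_\beta\setminus\delta)$ for every large
enough $\alpha<\delta$. Apply the induction hypothesis to this ordinal.
\end{proof}

\begin{claim}\label{z3}
There are functions $r_\beta:\beta\to\kappa$, for $\beta<\kappa^+$, such that,
letting $N_\xi(\beta)=\{\gamma<\beta:r_\beta(\gamma)<\xi\}$:
\begin{enumerate}
\item[(a)] $|N_\xi(\beta)|<\kappa$ for every $\xi<\kappa$;
\item[(b)] if $\delta<\beta$, then $r_\delta$ and $r_\beta\rest\delta$ differ at
fewer than $\kappa$ points;
\item[(c)] if $\delta<\beta$, then for every large enough $\xi<\kappa$ we have
$\delta\in N_\xi(\beta)$ and $N_\xi(\beta)\cap\delta=N_\xi(\delta)$.
\end{enumerate}
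\end{claim}

\begin{proof}
Let $r_0=\emptyset$ and $r_{\beta+1}=r_\beta\cup\{(\beta,0)\}$. For limit
$\beta$, let $\langle\beta_j:j<\cf(\beta)\rangle$ list $C_\beta$ in increasing
order, and put
\[
r_\beta(\gamma)=\max\{j,\,r_{\beta_{j+1}}(\gamma)\}
\quad\text{for }\gamma\in[\beta_j,\beta_{j+1}).
\]
We check (a) and (b) by induction; only the limit case needs an argument. The
set $N_\xi(\beta)$ is covered by the sets $N_\xi(\beta_{j+1})$ with $j<\xi$,
which gives (a). An ordinal $\delta<\beta$ meets fewer than $\kappa$ of the
intervals $[\beta_j,\beta_{j+1})$. On such an interval $r_\beta$ agrees with
$r_{\beta_{j+1}}$ outside $N_j(\beta_{j+1})$. Also $r_{\beta_{j+1}}$ and
$r_\delta$ differ at fewer than $\kappa$ points of their common domain. This
gives (b).

For (c), take $\xi$ above $r_\beta(\delta)$ and above all values of $r_\delta$
and $r_\beta$ at the points where they differ.
\end{proof}

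Note that $N_0(\beta)=\emptyset$ and that
$\langle N_\xi(\beta):\xi<\kappa\rangle$ is increasing and continuous.

\begin{observation}\label{z4}
If $\kappa$ is uncountable and $\kappa^{<\kappa}>\kappa$, then
$\kappa^+\nrightarrow(\kappa^+,\kappa)^2$.
\end{observation}

\begin{proof}
There is an infinite cardinal $\theta<\kappa$ with $\kappa^\theta>\kappa$. Take
distinct $x_\beta\in{}^\theta\kappa$ for $\beta<\kappa^+$, and join
$\alpha<\beta$ when $x_\beta\lex x_\alpha$. As $\theta^+\le\kappa$, it suffices
to show that ${}^\theta\kappa$ has no increasing sequence of length $\kappa^+$
and no decreasing sequence of length $\theta^+$.

Along a sequence of either kind, we show by induction on $i\le\theta$ that the
restrictions to $i$ are eventually constant. At limit $i$ this holds because the
length is regular and $>\theta$. At a successor step, the next coordinate is
eventually monotone, hence eventually constant. The case $i=\theta$ is a
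contradiction.
\end{proof}

\section{On twins; a colouring of splittings}

\begin{hypothesis}\label{a1}
1) $\kappa=\kappa^{<\kappa}>\aleph_0$ and $\lambda=\kappa^+$.

\noindent
2) The sets $N_\xi(\beta)$ are as in \ref{z3}.
\end{hypothesis}

\begin{definition}\label{a2}
1) A \emph{system} is a sequence $y=\langle y_\beta:\beta<\lambda\rangle$ of
pairwise distinct functions from $\kappa$ to $\cH(\kappa)$. We write
$\Delta_y(\beta,\beta')$ for $\Delta(y_\beta,y_{\beta'})$.

\noindent
2) Distinct $\delta,\delta'<\lambda$ are \emph{$y$-twins} when
$N_\xi(\delta)=N_\xi(\delta')$ for every $\xi\le\Delta_y(\delta,\delta')$.

\noindent
3) $J_y$ is the family of all $S\subseteq\lambda$ for which some function
$g:S\to\kappa$ takes distinct values on any two $y$-twins from $S$.
\end{definition}

Clearly $J_y$ contains the singletons and is closed under subsets and under
unions of $\kappa$ sets.

\begin{claim}\label{a3}
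For some system $y$ we have $\lambda\notin J_y$.
\end{claim}

\begin{proof}
Suppose not, and let $y^0$ be any system.
\begin{enumerate}
\item[$(*)_1$] By induction on $k<\omega$ we choose $g_k$ and a system
$y^{k+1}$ such that:
\begin{enumerate}
\item[(a)] $g_k:\lambda\to\kappa$ witnesses that $\lambda\in J_{y^k}$;
\item[(b)] $y^{k+1}_\beta(\xi)=\bigl(y^k_\beta(\xi),\,
\langle g_k(\gamma):\gamma\in N_{\xi+1}(\beta)\rangle\bigr)$.
\end{enumerate}
\end{enumerate}
Let $g(\beta)=\langle g_k(\beta):k<\omega\rangle$. Since
$\kappa^{\aleph_0}=\kappa$, the function $g$ is not one-to-one. So we can choose
$\delta<\delta'$ such that
\begin{enumerate}
\item[$(*)_2$] $g(\delta)=g(\delta')$, and $g\rest\delta'$ is one-to-one.
\end{enumerate}
By $(*)_1$(b), the ordinals $\Delta_{y^k}(\delta,\delta')$ do not increase with
$k$. Let $\zeta$ be the least of them, attained at $k_*$.
\begin{enumerate}
\item[$(*)_3$] If $\xi<\zeta$, then $N_{\xi+1}(\delta)=N_{\xi+1}(\delta')$.
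\end{enumerate}
[Why? We have $y^{k+1}_\delta(\xi)=y^{k+1}_{\delta'}(\xi)$ for every $k$. So
the two sets have the same order type, and corresponding elements
$\gamma,\gamma'$ satisfy $g_k(\gamma)=g_k(\gamma')$ for every $k$. Both
$\gamma$ and $\gamma'$ are below $\delta'$, so $\gamma=\gamma'$ by $(*)_2$.]

By $(*)_3$ and continuity, $N_\xi(\delta)=N_\xi(\delta')$ for every
$\xi\le\zeta$. Thus $\delta,\delta'$ are $y^{k_*}$-twins. But
$g_{k_*}(\delta)=g_{k_*}(\delta')$, contradicting $(*)_1$(a).
\end{proof}

\begin{claim}\label{a4}
There are a system $y$ and a function $\chi:\lambda\to{}^\omega\omega$ such that
$\chi^{-1}\{f\}\notin J_y$ for every $f\in{}^\omega\omega$.
\end{claim}

\begin{proof}
Take $y$ from \ref{a3}. Ulam's theorem \cite{Ul} says that, for a proper
$\kappa^+$-complete ideal on $\kappa^+$ containing the singletons, there are
$\kappa^+$ pairwise disjoint sets outside the ideal. Apply it to $J_y$, and
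recall that $2^{\aleph_0}\le\kappa$.
\end{proof}

\begin{theorem}\label{a5}
There is a pair $(z,m)$ satisfying:
\begin{enumerate}
\item[(a)] $z=\langle z_\beta:\beta<\lambda\rangle$ is a sequence of pairwise
distinct members of ${}^\kappa\kappa$;
\item[(b)] $m$ is a function from $[\kappa]^2$ to $\omega$;
\item[(c)] for every $Z\in[\lambda]^\lambda$ and $n<\omega$ there are distinct
$\beta,\beta'\in Z$ such that $m\{z_\beta(\xi),z_{\beta'}(\xi)\}\ge n$, where
$\xi=\Delta(z_\beta,z_{\beta'})$.
\end{enumerate}
\end{theorem}

\begin{proof}
As $|\cH(\kappa)|=\kappa$, it suffices to find a system $z$ and a function
$m:[\cH(\kappa)]^2\to\omega$ satisfying (c). Let $y^0$ and $\chi$ be as in
\ref{a4}. We first list the candidates.
\begin{enumerate}
\item[$(*)_1$] For a system $y$, define $\hat y$ by
\[
\hat y_\beta(\xi)=\bigl\langle(\chi(\gamma),y_\gamma(\xi)):
\gamma\in N_\xi(\beta)\cup\{\beta\}\bigr\rangle .
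\]
This is a system, since $y_\beta(\xi)$ can be read from the last entry.
\item[$(*)_2$] For $k<\omega$, define $m_k:[\cH(\kappa)]^2\to\omega$ as follows.
Suppose that $u,v$ are sequences which first differ at a position where both are
defined, and that their entries there are pairs with the same first coordinate
$f\in{}^\omega\omega$. Then $m_k\{u,v\}=f(k)$. In all other cases
$m_k\{u,v\}=0$.
\end{enumerate}
Suppose that no pair $(\hat y,m_k)$ satisfies (c).
\begin{enumerate}
\item[$(*)_3$] By induction on $k<\omega$ we choose $Z_k$, $n_k$,
$\langle\beta^k_\delta:\delta<\lambda\rangle$ and a system $y^{k+1}$ such that:
\begin{enumerate}
\item[(a)] $Z_k$ and $n_k$ witness that $(\hat y^k,m_k)$ fails (c);
\item[(b)] $\beta^k_\delta\in Z_k$ is strictly increasing with $\delta$, and
$\beta^k_\delta>\delta$;
\item[(c)] $y^{k+1}_\delta(\xi)=
\bigl(y^k_\delta(\xi),\,\hat y^k_{\beta^k_\delta}(\xi)\bigr)$.
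\end{enumerate}
\end{enumerate}
Let $f=\langle n_k:k<\omega\rangle$ and $S=\chi^{-1}\{f\}$. By \ref{z3}(c) and
as $\cf(\kappa)>\aleph_0$, for each $\delta\in S$ there is
$\theta_\delta<\kappa$ such that
\begin{enumerate}
\item[$(*)_4$] if $k<\omega$ and $\theta_\delta\le\xi<\kappa$, then
$\delta\in N_\xi(\beta^k_\delta)$ and
$N_\xi(\beta^k_\delta)\cap\delta=N_\xi(\delta)$.
\end{enumerate}
The function $\delta\mapsto\langle y^k_\delta\rest\theta_\delta:k<\omega\rangle$
takes at most $\kappa$ values, and $S\notin J_{y^0}$. So it takes the same value
on two $y^0$-twins $\delta,\delta'\in S$. In particular
\[
\theta_\delta=\theta_{\delta'}\le\Delta_{y^k}(\delta,\delta')
\quad\text{for every }k .
\]
By $(*)_3$(c), the ordinals $\Delta_{y^k}(\delta,\delta')$ do not increase with
$k$. Hence we can fix $k$ and $\zeta$ with
\[
\zeta=\Delta_{y^k}(\delta,\delta')=\Delta_{y^{k+1}}(\delta,\delta').
\]
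Let $\beta=\beta^k_\delta$ and $\beta'=\beta^k_{\delta'}$. These are distinct
members of $Z_k$.
\begin{enumerate}
\item[$(*)_5$] $\hat y^k_\beta\rest\zeta=\hat y^k_{\beta'}\rest\zeta$.
\end{enumerate}
[Why? By $(*)_3$(c), as $y^{k+1}_\delta\rest\zeta=y^{k+1}_{\delta'}\rest\zeta$.]
\begin{enumerate}
\item[$(*)_6$] $\hat y^k_\beta(\zeta)\ne\hat y^k_{\beta'}(\zeta)$, and
$m_k\{\hat y^k_\beta(\zeta),\hat y^k_{\beta'}(\zeta)\}=n_k$.
\end{enumerate}
[Why? Since $\delta,\delta'$ are $y^0$-twins and
$\zeta\le\Delta_{y^0}(\delta,\delta')$, the sets $N_\zeta(\delta)$ and
$N_\zeta(\delta')$ are equal; call this set $N$. By $(*)_4$, the increasing
listing of $N_\zeta(\beta)$ starts with $N$ followed by $\delta$. That of
$N_\zeta(\beta')$ starts with $N$ followed by $\delta'$. So the sequences
$\hat y^k_\beta(\zeta)$ and $\hat y^k_{\beta'}(\zeta)$ agree below position
$\otp(N)$. At that position their entries are $(f,y^k_\delta(\zeta))$ and
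$(f,y^k_{\delta'}(\zeta))$, which are distinct by the choice of $\zeta$. Now use
$(*)_2$ and $f(k)=n_k$.]

Together, $(*)_5$ and $(*)_6$ contradict $(*)_3$(a).
\end{proof}

\section{The graph; failure in ZFC}

\begin{hypothesis}\label{b1}
1) $\kappa=\kappa^{<\kappa}>\aleph_0$ and $\lambda=\kappa^+$.

\noindent
2) $(z,m)$ is as in \ref{a5}.
\end{hypothesis}

\begin{definition}\label{b2}
1) For distinct $\alpha,\beta<\lambda$, let
$\Delta(\alpha,\beta)=\Delta(z_\alpha,z_\beta)$. Let
$\bc(\alpha,\beta)=m\{z_\alpha(\xi),z_\beta(\xi)\}$, where
$\xi=\Delta(\alpha,\beta)$.

\noindent
2) For $Z\subseteq\lambda$ and $s\in{}^{<\kappa}\kappa$, let
$Z[s]=\{\alpha\in Z:s\subseteq z_\alpha\}$.

\noindent
3) $G$ is the graph on $\lambda$ in which $\alpha<\beta$ are joined if and only
if:
\begin{enumerate}
\item[(a)] $z_\alpha\lex z_\beta$, and
\item[(b)] $\rho_2(\alpha,\beta)\le\bc(\alpha,\beta)$.
\end{enumerate}
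\end{definition}

\begin{claim}\label{b3}
$G$ has no clique of order type $\opow{\kappa}{\omega}\cdot\kappa+2$.
\end{claim}

\begin{proof}
Suppose that $X\cup\{\beta,\beta'\}$ is a clique, where
$\otp(X)=\opow{\kappa}{\omega}\cdot\kappa$ and $X\subseteq\beta<\beta'$. The
order type of $X$ has cofinality $\kappa$. So a non-decreasing function from a
final segment of $X$ into an ordinal $<\kappa$ is eventually constant. We use
this twice.

By \ref{b2}(3)(a), the map $\alpha\mapsto z_\alpha$ is $\lex$-increasing on the
clique. By \ref{z1}(1), the function $\alpha\mapsto\Delta(\alpha,\beta')$ is
non-decreasing on $X$ and is bounded by $\Delta(\beta,\beta')<\kappa$. So it has
a constant value $\xi$ on a final segment of $X$. On that segment
$z_\alpha\rest\xi=z_{\beta'}\rest\xi$, so $z_\alpha(\xi)$ is non-decreasing in
$\alpha$ and smaller than $z_{\beta'}(\xi)$. Hence $z_\alpha(\xi)$ is constant
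on a further non-empty final segment $X'$.

It follows that $\bc(\alpha,\beta')$ has a constant value $n$ for $\alpha\in X'$.
By \ref{b2}(3)(b) we get $X'\subseteq A_n(\beta')$. But
$\otp(X')\ge\opow{\kappa}{\omega}>\opow{\kappa}{n}+1$, contradicting
\ref{z2}(1).
\end{proof}

\begin{claim}\label{b4}
If $Z\in[\lambda]^\lambda$, then there are $s\in{}^{<\kappa}\kappa$ and
$\beta_\ell\in Z$, for $\ell<\omega$, such that:
\begin{enumerate}
\item[(a)] $|Z[s]|=\lambda$;
\item[(b)] if $\alpha<\lambda$, $s\subseteq z_\alpha$ and $\ell<\omega$, then
$z_\alpha\lex z_{\beta_\ell}$ and $\bc(\alpha,\beta_\ell)\ge\ell$.
\end{enumerate}
\end{claim}

\begin{proof}
Let $Y_\ell$ be the set of $\alpha\in Z$ for which some $\beta\in Z$ satisfies
$z_\alpha\lex z_\beta$ and $\bc(\alpha,\beta)\ge\ell$.
\begin{enumerate}
\item[$(*)_1$] $|Z\setminus Y_\ell|\le\kappa$.
\end{enumerate}
[Why? Otherwise, by \ref{a5}(c), some pair from $Z\setminus Y_\ell$ has
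$\bc$-value $\ge\ell$. Its lexicographically smaller member belongs to
$Y_\ell$.]
\begin{enumerate}
\item[$(*)_2$] For all but at most $\kappa$ many $\alpha\in Z$, we have
$|Z[z_\alpha\rest\xi]|=\lambda$ for every $\xi<\kappa$.
\end{enumerate}
[Why? The exceptions lie in the union of those $Z[t]$ which have cardinality
$\le\kappa$, and there are only $\kappa$ sequences $t$.]

So we can choose $\alpha_*\in\bigcap_{\ell<\omega}Y_\ell$ which is not an
exception in $(*)_2$. Let $\beta_\ell$ witness that $\alpha_*\in Y_\ell$. Choose
$\zeta<\kappa$ greater than every $\Delta(\alpha_*,\beta_\ell)$, and let
$s=z_{\alpha_*}\rest\zeta$. Then (a) holds. If $s\subseteq z_\alpha$, then
$z_\alpha$ splits from $z_{\beta_\ell}$ at the same level as $z_{\alpha_*}$
does, and with the same value. This gives (b).
\end{proof}

\begin{claim}\label{b5}
$G$ has no independent set of cardinality $\lambda$.
\end{claim}

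\begin{proof}
Let $H\in[\lambda]^\lambda$; we find an edge inside $H$. The intersection of
$\kappa$ clubs of $\lambda$ is a club, and ${}^{<\kappa}\kappa$ has cardinality
$\kappa$. So there is $\delta<\lambda$ of cofinality $\kappa$ such that
\begin{enumerate}
\item[$(*)_1$] if $s\in{}^{<\kappa}\kappa$ and $|H[s]|=\lambda$, then
$H[s]\cap\delta$ is unbounded in $\delta$.
\end{enumerate}
Choose $n<\omega$ such that
\[
Z=\{\beta\in H\setminus\delta:\rho_2(\delta,\beta)=n\}
\]
has cardinality $\lambda$. Let $s$ and $\langle\beta_\ell:\ell<\omega\rangle$ be
given by \ref{b4} for $Z$. By \ref{z2}(2), and as $\cf(\delta)>\aleph_0$, there
is $\eta<\delta$ such that
\begin{enumerate}
\item[$(*)_2$] if $\eta<\alpha<\delta$ and $\ell<\omega$, then
$\rho_2(\alpha,\beta_\ell)=n+\rho_2(\alpha,\delta)$.
\end{enumerate}
By \ref{b4}(a) and $(*)_1$, there is $\alpha\in H[s]$ with $\eta<\alpha<\delta$.
Let $\ell=n+\rho_2(\alpha,\delta)$. Then $\alpha<\beta_\ell$, and by $(*)_2$ and
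\ref{b4}(b),
\[
z_\alpha\lex z_{\beta_\ell}
\quad\text{and}\quad
\rho_2(\alpha,\beta_\ell)=\ell\le\bc(\alpha,\beta_\ell).
\]
So $\{\alpha,\beta_\ell\}\subseteq H$ is an edge of $G$.
\end{proof}

We now drop Hypothesis \ref{b1}.

\begin{conclusion}\label{b6}
Theorem \ref{x2} holds. In particular,
\[
\omega_2\nrightarrow
\bigl(\omega_2,\ \opow{\omega_1}{\omega}\cdot\omega_1+2\bigr)^2 .
\]
\end{conclusion}

\begin{proof}
If $\kappa^{<\kappa}>\kappa$, use \ref{z4}. Otherwise, by \ref{a5} we can assume
\ref{b1}, and $G$ is a counterexample by \ref{b3} and \ref{b5}.
\end{proof}

\begin{conclusion}\label{b7}
For a cardinal $\lambda>\aleph_1$ the following are equivalent:
\begin{enumerate}
\item[(A)] $\lambda\to(\lambda,\alpha)^2$ for every $\alpha<\lambda$;
\item[(B)] $\lambda$ is strongly inaccessible.
\end{enumerate}
\end{conclusion}

\begin{proof}
The Erd\H{o}s--Rado theorem gives $\lambda\to(\lambda,\theta+1)^2$ whenever
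$\theta<\lambda$ are infinite regular cardinals and $\nu^{<\theta}<\lambda$ for
every $\nu<\lambda$; see \cite{ER}, \cite{EHMR}. So (B) implies (A). Now assume
that (B) fails.

\smallskip\noindent
\underline{Case 1}: $\lambda$ is singular.

Partition $\lambda$ into $\cf(\lambda)$ sets of cardinality $<\lambda$, and join
points lying in different parts. This shows that
$\lambda\nrightarrow(\lambda,\cf(\lambda)^+)^2$.

\smallskip\noindent
\underline{Case 2}: $\lambda$ is a limit cardinal, and $2^\nu\ge\lambda$ for
some $\nu<\lambda$.

Then $\nu^+<\lambda$, and Sierpi\'nski's relation
$2^\nu\nrightarrow(\nu^+,\nu^+)^2$ applies.

\smallskip\noindent
\underline{Case 3}: $\lambda$ is a successor cardinal.

Use \ref{b6}.
\end{proof}

\section{A smaller ordinal from a forcing axiom}

One might hope that a forcing axiom would at least give positive relations for
ordinals a little above $\kappa$. At successor cardinals $\kappa$ its effect is
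the opposite. Recall that $\mathfrak b_\kappa>\kappa^+$ means that any
$\kappa^+$ functions from $\kappa$ to $\kappa$ are eventually dominated by a
single function. This is a standard consequence of the axiom of \cite{Sh80} for
$\kappa^+$ dense sets.

The diagonalization below is of the kind used by Prikry \cite{Pr} for polarized
relations, and for $\kappa=\aleph_1$ we regard the result as a variant of his.

\begin{claim}\label{c1}
If $\kappa=\mu^+=2^\mu$ and $\mathfrak b_\kappa>\kappa^+$, then
$\kappa^+\nrightarrow(\kappa^+,\kappa+\omega)^2$.
\end{claim}

\begin{proof}
Let $\lambda=\kappa^+$. Fix distinct $x_\beta\in{}^\kappa2$ for $\beta<\lambda$,
and functions $r_\beta$ as in \ref{z3}. A \emph{comb} is a sequence
$b=\langle(t_\ell,\beta_\ell):\ell<\mu\rangle$, where the
$t_\ell\in{}^{<\kappa}2$ are pairwise distinct and $\beta_\ell<\lambda$. There
are $\lambda^\mu=\lambda$ combs.
\begin{enumerate}
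\item[$(*)_1$] There are partial functions $F_\xi$ on ${}^{<\kappa}2$, for
$\xi<\kappa$, such that for every comb $b$ and every large enough $\xi<\kappa$,
some $\ell<\mu$ satisfies $F_\xi(t_\ell)=x_{\beta_\ell}\rest\xi$.
\end{enumerate}
[Why? List $\cH(\kappa)$ in order type $\kappa$. Let $g_b(\xi)$ be the index of
$b^\xi=\langle(t_\ell,x_{\beta_\ell}\rest\xi):\ell<\mu\rangle$ in this list, and
let $g$ eventually dominate every $g_b$. For each $\xi$, at most $\mu$ of the
sequences $b^\xi$ have index $<g(\xi)$. Treat them one at a time, in order type
$\le\mu$. At each step some $t_\ell$ has not yet been used, and we define
$F_\xi(t_\ell)$ as required.]

Join $\alpha<\beta$ when $x_\alpha\lex x_\beta$ and, for $\xi=r_\beta(\alpha)$,
\[
F_\xi\bigl(x_\beta\rest(\Delta(x_\alpha,x_\beta)+1)\bigr)=x_\beta\rest\xi .
\]
We shall use the following consequence of \ref{z3}(a),(b).
\begin{enumerate}
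\item[$(*)_2$] Let $A,B\subseteq\lambda$, where $|A|=\kappa$, $0<|B|\le\mu$ and
$A\subseteq\min(B)$, and let $\xi_0<\kappa$. Then there are $\alpha\in A$ and
$\xi>\xi_0$ with $r_\beta(\alpha)=\xi$ for all $\beta\in B$.
\end{enumerate}

\smallskip\noindent
\underline{There is no clique of order type $\kappa+\omega$.}

Suppose that $A$, of order type $\kappa$, is followed in a clique by
$\beta_0<\beta_1<\dots$. Apply $(*)_2$ with $\xi_0$ above all the ordinals
$\Delta(x_{\beta_n},x_{\beta_{n'}})$, to get $\alpha$ and $\xi$. By \ref{z1}(1),
the ordinals $\Delta(x_\alpha,x_{\beta_n})$ do not increase with $n$. So they
have the same value $\zeta$ for some $n<n'$. Then
$x_{\beta_n}\rest(\zeta+1)=x_{\beta_{n'}}\rest(\zeta+1)$. The definition of the
edges gives $x_{\beta_n}\rest\xi=x_{\beta_{n'}}\rest\xi$, contradicting
$\xi>\xi_0$.

\smallskip\noindent
\underline{There is no independent set of cardinality $\lambda$.}

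Let $H\in[\lambda]^\lambda$. Let $T$ be the set of $t\in{}^{<\kappa}2$ such that
$t\subseteq x_\beta$ for $\lambda$ many $\beta\in H$. All but at most $\kappa$
of the $x_\beta$ with $\beta\in H$ are branches of $T$. For a branch $x$ of $T$
let
\[
L(x)=\{\zeta<\kappa:x(\zeta)=0\text{ and }
(x\rest\zeta)^\frown\langle1\rangle\in T\}.
\]
If $L(x)\subseteq\zeta_0<\kappa$, then $x$ is determined by $x\rest\zeta_0$ and
$T$. So we can fix a branch $x$ with $L(x)$ unbounded.

Choose distinct $\zeta_\ell\in L(x)$ for $\ell<\mu$, and $\zeta<\kappa$ above
all of them. Let $t_\ell=(x\rest\zeta_\ell)^\frown\langle1\rangle$. Choose
$A\in[H]^\kappa$ with $x\rest\zeta\subseteq x_\alpha$ for all $\alpha\in A$.
Then choose $\beta_\ell\in H$ above $\sup(A)$ with
$t_\ell\subseteq x_{\beta_\ell}$. By $(*)_1$ and $(*)_2$ there are $\alpha\in A$
and $\ell<\mu$ such that $F_\xi(t_\ell)=x_{\beta_\ell}\rest\xi$ for
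$\xi=r_{\beta_\ell}(\alpha)$. As $\Delta(x_\alpha,x_{\beta_\ell})=\zeta_\ell$
and $x_\alpha\lex x_{\beta_\ell}$, the pair $\{\alpha,\beta_\ell\}$ is an edge.
\end{proof}

\begin{conclusion}\label{c2}
If $\omega_2\to(\omega_2,\omega_1+\omega)^2$, then $2^{\aleph_0}=\aleph_1$ and
$\mathfrak b_{\aleph_1}=\aleph_2<2^{\aleph_1}$.
\end{conclusion}

\begin{proof}
Use \ref{z4}, then \ref{c1}, then Hajnal's theorem \cite{Ha} that
$2^{\aleph_1}=\aleph_2$ implies
$\omega_2\nrightarrow(\omega_2,\omega_1+2)^2$.
\end{proof}

\begin{question}\label{c3}
1) For $\kappa=\kappa^{<\kappa}>\aleph_0$, the least $\alpha$ with
$\kappa^+\nrightarrow(\kappa^+,\alpha)^2$ lies between $\kappa+2$ and
$\opow{\kappa}{\omega}\cdot\kappa+2$. Can it be larger than $\kappa+2$? Can the
upper bound be attained, say for a measurable $\kappa$?

\noindent
2) Our proof uses the whole of $\kappa^+$ to find an edge. So it says nothing
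about the balanced relations studied in \cite{FH}. Is it consistent that
$\omega_2\to(\alpha,\alpha)^2$ for every $\alpha<\omega_2$?
\end{question}

\end{document}
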